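\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amsfonts, amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\rn}{\mathbb R^n}
\newcommand{\sn}{S^{n-1}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\bV}{\bar V}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cof}{\operatorname{cof}}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}

\title[Dar's conjecture and the spectrum of a pair]{Dar's conjecture and the spectrum of a pair of convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A pair of convex bodies with enough common hyperplane symmetries is shown
to have a spectrum: one probability measure that bounds the volume of every
concave mean of the two bodies. This proves Dar's conjecture for such pairs
in all dimensions, in particular for unconditional bodies. It also gives a
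harmonic strengthening of the logarithmic Brunn--Minkowski inequality, and
determines which functions of the ratio of the support functions compare the
two cone-volume measures.
\end{abstract}

\maketitle

\section{Introduction}

We work in $\rn$ with $n\ge2$. By a {\it convex body} we mean a compact
convex set with interior points. Its volume, support function and surface
area measure are written $V(K)$, $h_K$ and $S_K$. When the origin is interior
to $K$, the {\it cone-volume measure} of $K$ and its normalization are
\[
dV_K=\frac1n h_K\,dS_K,\qquad \bV_K=V_K/V(K).
\]
The {\it Wulff shape} of a positive continuous function $g$ on $\sn$ is
\[
[g]=\{x\in\rn: x\cdot u\le g(u)\text{ for all }u\in\sn\}.
\]

B\"or\"oczky, Lutwak, Yang and Zhang \cite{BLYZ13} characterized the
cone-volume measures of origin-symmetric bodies. The question of uniqueness
led them \cite{BLYZ12} to conjecture, for origin-symmetric $K$ and $L$, the
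{\it logarithmic Brunn--Minkowski inequality}
\begin{equation}\label{logBM}
V([h_K^{1-\lambda}h_L^\lambda])\ge V(K)^{1-\lambda}V(L)^\lambda,
\qquad 0<\lambda<1,
\end{equation}
and its equivalent form, the {\it logarithmic Minkowski inequality}
\begin{equation}\label{logM}
\int_{\sn}\log\frac{h_L}{h_K}\,d\bV_K\ge\frac1n\log\frac{V(L)}{V(K)}.
\end{equation}
They proved the planar case. Saroglou \cite{Sar} treated unconditional
bodies, B\"or\"oczky and Kalantzopoulos \cite{BK} bodies with $n$ independent
hyperplane symmetries, van Handel \cite{vH} the case where $K$ in
\eqref{logM} is a zonoid, and Lu \cite{Lu} origin-symmetric bodies with $n-2$
orthogonal hyperplane symmetries. The general case was proved recently in a
preprint of OpenAI \cite{OAI}. Liu, Sun and Xiong \cite{LSX} extended it to
bodies with centroid at the origin and found the equality cases.

In the plane, more than \eqref{logBM} is true, and one would like to know how
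much of this persists in higher dimensions. The best known question of this
kind goes back to 1999.

\vskip 6pt
\noindent
{\bf Dar's conjecture} \cite{Dar}{\bf .}
If $K,L$ are convex bodies in $\rn$ and $M=\max_{x\in\rn}V(K\cap(x+L))$, then
\begin{equation}\label{dar}
V(K+L)^{1/n}\ge M^{1/n}+\Big(\frac{V(K)V(L)}{M}\Big)^{1/n}.
\end{equation}
\vskip 6pt

This sharpens the Brunn--Minkowski inequality by taking the overlap of the
bodies into account. Dar verified it in a few special cases, among them an
unconditional body paired with a diagonal image of itself. Xi and Leng
\cite{XL} proved it in the plane. We know of no earlier proof for general
unconditional pairs in higher dimensions.

A second question concerns cone-volume measures directly.

\vskip 6pt
\noindent
{\bf Comparison problem.}
For which continuous $f:(0,\infty)\to\R$ does
\begin{equation}\label{comp}
\int_{\sn}f\Big(\frac{h_K}{h_L}\Big)\,d\bV_K\le
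\int_{\sn}f\Big(\frac{h_K}{h_L}\Big)\,d\bV_L
\end{equation}
hold for all pairs $K,L$ in a given class?
\vskip 6pt

For $f=\log$, inequality \eqref{comp} is the sum of two instances of
\eqref{logM}. For $f(s)=s$ and origin-symmetric planar bodies, it is the
inequality used by Gage \cite{Gage} in his study of anisotropic curve
shortening. The case $f(s)=s$ implies \eqref{logM}; see Section 6.

We approach both questions through one notion. A {\it mean function} is a
concave function $\phi:(0,\infty)\to(0,\infty)$. For bodies containing the
origin in their interiors, put
\[
K+_\phi L=[\,h_K\,\phi(h_L/h_K)\,].
\]
The functions $1+s$, $\min\{1,s\}$ and $s^\lambda$ give $K+L$, $K\cap L$ and
the body in \eqref{logBM}. The function $s/(1+s)$ gives the {\it parallel sum}
\[
K:L=\Big[\frac{h_Kh_L}{h_K+h_L}\Big].
\]

\begin{defi}
A {\it spectrum} of the pair $(K,L)$ is a Borel probability measure $\pi$ on
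$(0,\infty)^n$, concentrated on the set where $s_1\cdots s_n=V(L)/V(K)$, such
that for every mean function $\phi$,
\begin{equation}\label{spec}
V(K+_\phi L)\ge V(K)\int\phi(s_1)\cdots\phi(s_n)\,d\pi(s).
\end{equation}
\end{defi}

For two centered boxes with parallel edges, the point mass at the vector of
edge ratios is a spectrum, and \eqref{spec} is an equality for every $\phi$.

\begin{defi}
The pair $(K,L)$ is {\it reflective} if there is a finite group $G$ generated
by hyperplane reflections, whose fixed subspace $E$ has dimension at most
$2$, such that both bodies are invariant under $G$ and under the linear map
that equals $-1$ on $E$ and $1$ on $E^\perp$.
\end{defi}

Reflective pairs include all unconditional pairs, all pairs with the
symmetries of a regular simplex, and all origin-symmetric pairs with $n-2$
common, mutually orthogonal, hyperplanes of symmetry. Our main theorem is the
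following.

\begin{theo}\label{main}
Every reflective pair of convex bodies in $\rn$ has a spectrum.
\end{theo}

Taking $\phi(s)=s^\lambda$ in \eqref{spec} gives \eqref{logBM}. The strength
of the theorem is that the same measure serves all mean functions, so that
different means can be played against each other.

\begin{theo}\label{volumes}
Every reflective pair of convex bodies in $\rn$ satisfies Dar's inequality
\eqref{dar}, and also
\begin{equation}\label{harm}
V(K+L)\,V(K:L)\ge V(K)\,V(L).
\end{equation}
\end{theo}

\begin{theo}\label{comparison}
Let $f:(0,\infty)\to\R$ be continuous. Then \eqref{comp} holds for all
reflective pairs in $\rn$ if and only if $f$ is concave and $s\mapsto f(1/s)$
is convex.
\end{theo}

In particular, Gage's inequality holds for reflective pairs in all
dimensions, and $f(s)=s^q/q$, with $q\ne0$, is admissible exactly when
$|q|\le1$.

These theorems fall short of the natural goal, which is to treat arbitrary
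origin-symmetric bodies. We do not know whether every origin-symmetric pair
has a spectrum, and we make no claim about \eqref{dar} or \eqref{harm} for
general pairs. Section 7 contains what we can prove without hyperplane
symmetries. There, Gage's inequality is established whenever $K$ is a zonoid.
For all origin-symmetric pairs, \eqref{comp} is established for $f(s)=s^q$,
$0<q<1$, up to a factor that does not depend on the dimension.

The proof of Theorem \ref{main} uses Knothe's triangular map \cite{Kno}, and
the restriction to a chamber of $G$ as in \cite{BK}. The planar step rests on
Bonnesen's inequality, as do \cite{BLYZ12} and \cite{XL}. The new step is to
apply the mean function to the diagonal derivatives of two triangular maps
and then integrate. A triangular map can be given arbitrary positive diagonal
derivatives, so no integrability condition arises. The results of \cite{OAI}
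and \cite{LSX} are used only in Theorem \ref{general}.

\section{Preliminaries}

Our reference for convex bodies is Schneider \cite{Sch}. Let $\cK^n_o$ be the
class of convex bodies with the origin in their interiors, and $\cK^n_e$ the
subclass of origin-symmetric bodies. The bodies of a reflective pair lie in
$\cK^n_o$, since they are invariant under a group that fixes only the origin.

Aleksandrov's variational formula says that for $K\in\cK^n_o$ and
$g\in C(\sn)$,
\begin{equation}\label{alek}
\frac{d}{d\varepsilon}\Big|_{\varepsilon=0}V([h_K(1+\varepsilon g)])
=nV(K)\int_{\sn}g\,d\bV_K.
\end{equation}

A mean function $\phi$ is positive and concave on $(0,\infty)$, hence
nondecreasing. Let
\[
\Lambda_\phi=\{(\alpha,\beta)\in[0,\infty)^2:\ \phi(s)\le\alpha+\beta s
\text{ for all }s>0\}.
\]
The coefficients of every supporting line of $\phi$ belong to $\Lambda_\phi$,
so $\phi(s)$ is the minimum of $\alpha+\beta s$ over $\Lambda_\phi$. Therefore
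\begin{equation}\label{inter}
K+_\phi L=\bigcap_{(\alpha,\beta)\in\Lambda_\phi}(\alpha K+\beta L).
\end{equation}

If $\psi$ is a mean function, then so is $\phi(s)=s\psi(1/s)$, and
$L+_\psi K=K+_\phi L$. It follows that if $\pi$ is a spectrum of $(K,L)$, then
its image under $s\mapsto(1/s_1,\dots,1/s_n)$ is a spectrum of $(L,K)$.

Let $G$ be a finite reflection group with fixed subspace $E$, and put
$k=n-\dim E$. We recall some standard facts (see \cite[Chapter 1]{Hum}). A
closed chamber $C\subset E^\perp$ of $G$ is a fundamental domain for the
action on $E^\perp$. It is the cone generated by a basis
$\omega_1,\dots,\omega_k$ of $E^\perp$ with $\omega_i\cdot\omega_j\ge0$.
Moreover, $gy\cdot u\le y\cdot u$ for all $y,u\in C$ and $g\in G$.

We identify $y=\sum y_i\omega_i\in C$ with $(y_1,\dots,y_k)\in[0,\infty)^k$,
and write $y'\le y$ if $y'_i\le y_i$ for all $i$. For a convex body $N$ and
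$y\in E^\perp$, let
\[
N_y=\{z\in E: y+z\in N\}.
\]
Write $V_E$ for volume in $E$; if $E$ is trivial, this is counting measure.
There is a constant $c>0$, depending only on $G$ and the basis, such that
every $G$-invariant convex body $N$ satisfies
\begin{equation}\label{chamber}
V(N)=c\int_{(0,\infty)^k}V_E(N_y)\,dy.
\end{equation}

\begin{lemma}\label{nested}
If $N$ is a $G$-invariant convex body, $y,y'\in C$, and $y'\le y$, then
$N_y\subset N_{y'}$.
\end{lemma}

\begin{proof}
Let $u\in E^\perp$, and let $u^*$ be the point of its orbit that lies in $C$.
Since $\omega_i\cdot u^*\ge0$ for each $i$,
\[
y'\cdot u\le y'\cdot u^*\le y\cdot u^*=\max_{g\in G}gy\cdot u.
\]
Thus $y'$ is a convex combination of the points $gy$. As $G$ fixes $E$, the
point $y'+z$ is the same convex combination of the points $g(y+z)$, for each
$z\in E$.
\end{proof}

\section{Spectra in dimension at most two}

\begin{lemma}\label{plane}
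Let $d\in\{1,2\}$, and let $K,L$ be origin-symmetric convex bodies in $\R^d$.
There are positive numbers $s_1,\dots,s_d$, depending continuously on
$(K,L)$, such that $\prod s_i=V(L)/V(K)$ and, for every mean function $\phi$,
\[
V(K+_\phi L)\ge V(K)\prod_{i=1}^d\phi(s_i).
\]
\end{lemma}

\begin{proof}
For $d=1$, take $s_1=V(L)/V(K)$.

Let $d=2$, and write $V(K,L)$ for the mixed area. By symmetry, the inradius
and circumradius of $L$ relative to $K$ are $r=\min h_L/h_K$ and
$R=\max h_L/h_K$. Blaschke's form of Bonnesen's inequality (see
\cite[Section 4]{BLYZ12}) states that
\[
V(L)-2tV(K,L)+t^2V(K)\le0\qquad\text{for }r\le t\le R.
\]
Hence this quadratic has real roots $s_1\le r\le R\le s_2$. Their product is
$V(L)/V(K)$, so both are positive, and they depend continuously on $(K,L)$.
For $\alpha,\beta\ge0$,
\begin{equation}\label{steiner}
V(\alpha K+\beta L)=V(K)(\alpha+\beta s_1)(\alpha+\beta s_2).
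\end{equation}

Let $\alpha+\beta s$ be the affine function that agrees with $\phi$ at $s_1$
and $s_2$; if $s_1=s_2$, take a supporting line there. Then $\beta\ge0$,
because $\phi$ is nondecreasing. Also $\alpha\ge0$, because
$\alpha+\beta s\ge\phi(s)>0$ for $0<s<s_1$. On $[s_1,s_2]$, which contains the
range of $h_L/h_K$, we have $\phi(s)\ge\alpha+\beta s$. So
$K+_\phi L\supset\alpha K+\beta L$, and \eqref{steiner} completes the proof.
\end{proof}

\section{Construction of the spectrum}

We need only the following one-sided change of variables formula.

\begin{lemma}\label{triangular}
For $i=1,\dots,k$, let $r_i:(0,1)^i\to(0,\infty)$ be a Borel function that is
integrable in its last variable. Define $R=(R_1,\dots,R_k)$ on $(0,1)^k$ by
\[
R_i(t)=\int_0^{t_i}r_i(t_1,\dots,t_{i-1},\tau)\,d\tau.
\]
Then for every Borel function $F\ge0$,
\[
\int_{(0,1)^k}F(R(t))\,r_1\cdots r_k\,dt\le\int_{(0,\infty)^k}F(y)\,dy.
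\]
\end{lemma}

\begin{proof}
Fix $t_1,\dots,t_{k-1}$. Only $R_k$ and $r_k$ depend on $t_k$, and
substitution in one variable gives
\[
\int_0^1F(R(t))\,r_k\,dt_k\le\int_0^\infty F(R_1,\dots,R_{k-1},y_k)\,dy_k.
\]
Now use induction on $k$, with $\int_0^\infty F(\,\cdot\,,y_k)\,dy_k$ in place
of $F$.
\end{proof}

The next lemma is Knothe's construction. The point to note is that, by the
symmetry of the body, each coordinate of the map starts at zero.

\begin{lemma}\label{knothe}
Let $K$ be a $G$-invariant convex body, and suppose $k\ge1$. There are Borel
functions $a_i:(0,1)^i\to(0,\infty)$, integrable in the last variable, such
that the map $X$ with coordinates
\[
X_i(t)=\int_0^{t_i}a_i(t_1,\dots,t_{i-1},\tau)\,d\tau
\]
takes $(0,1)^k$ into the interior of the projection of $K$ onto $E^\perp$, and
\begin{equation}\label{jac}
a_1\cdots a_k\,V_E(K_{X(t)})=V(K)/c\qquad\text{for all }t\in(0,1)^k.
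\end{equation}
\end{lemma}

\begin{proof}
Let $P=K\cap(C+E)$, and let $\Omega_i$ be the interior of the image of $P$
under the map $y+z\mapsto(y_1,\dots,y_i)$. Put $p_k(y)=V_E(K_y)$ and
\[
p_{i-1}(y_1,\dots,y_{i-1})=\int_0^\infty p_i(y_1,\dots,y_i)\,dy_i.
\]
By \eqref{chamber}, $p_0=V(K)/c$. Up to a constant factor, $p_i$ is the volume
of a family of parallel sections of the convex body $P$. So it is positive
and continuous on $\Omega_i$, and it vanishes at the points of $(0,\infty)^i$
outside the closure of $\Omega_i$.

For $y'\in\Omega_{i-1}$, the set $\{\tau:(y',\tau)\in\Omega_i\}$ is a nonempty
bounded open interval. By Lemma \ref{nested}, its left endpoint is $0$. We can
therefore define $X_i=X_i(t_1,\dots,t_i)$ recursively by
\[
\int_0^{X_i}p_i(X_1,\dots,X_{i-1},\tau)\,d\tau=t_i\,p_{i-1}(X_1,\dots,X_{i-1}).
\]
These functions are Borel, and $(X_1,\dots,X_i)\in\Omega_i$. As a function of
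$t_i$, the coordinate $X_i$ is bounded, is continuously differentiable, and
tends to $0$ with $t_i$. Its derivative is
\[
a_i=p_{i-1}(X_1,\dots,X_{i-1})\big/p_i(X_1,\dots,X_i).
\]
The product of the $a_i$ telescopes, which gives \eqref{jac}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $k=0$, the theorem is Lemma \ref{plane}. Let $k\ge1$. Apply Lemma
\ref{knothe} to $K$, obtaining $a_i$ and $X$, and to $L$, obtaining $b_i$ and
$Y$. For $t\in(0,1)^k$, put
\[
s_i(t)=b_i/a_i,\qquad i=1,\dots,k.
\]
The sections $K_{X(t)}$ and $L_{Y(t)}$ are origin-symmetric convex bodies in
$E$. Let $s_{k+1}(t),\dots,s_n(t)$ be the numbers that Lemma \ref{plane}
assigns to them; there are none if $E$ is trivial. Sections through the
interior of a convex body vary continuously, so all the $s_i$ are Borel
functions of $t$.

Define $\pi$ as the image of Lebesgue measure on $(0,1)^k$ under
$t\mapsto(s_1(t),\dots,s_n(t))$. By \eqref{jac},
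\[
s_1\cdots s_n=\frac{b_1\cdots b_k\,V_E(L_Y)}{a_1\cdots a_k\,V_E(K_X)}
=\frac{V(L)}{V(K)}.
\]

Now let $\phi$ be a mean function, and let $N=K+_\phi L$. This body is
$G$-invariant. Put
\[
r_i=a_i\,\phi(b_i/a_i),\qquad i=1,\dots,k.
\]
For each $(\alpha,\beta)\in\Lambda_\phi$, we have
$r_i\le\alpha a_i+\beta b_i$. So the map $R$ of Lemma \ref{triangular} is
defined, and integration in $t_i$ gives
\[
R(t)\le\alpha X(t)+\beta Y(t).
\]
Lemma \ref{nested}, applied to $\alpha K+\beta L$, now yields
\[
(\alpha K+\beta L)_{R(t)}\supset(\alpha K+\beta L)_{\alpha X(t)+\beta Y(t)}
\supset\alpha K_{X(t)}+\beta L_{Y(t)}.
\]
The point $R(t)$ does not depend on $(\alpha,\beta)$. Intersecting over
$\Lambda_\phi$ and using \eqref{inter} in $\rn$ and in $E$, we get
\[
N_{R(t)}\supset K_{X(t)}+_\phi L_{Y(t)}.
\]
If $E$ is trivial, this just says that $R(t)\in N$. From \eqref{chamber},
Lemma \ref{triangular}, Lemma \ref{plane} and \eqref{jac}, in that order, we
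conclude that
\begin{align*}
V(N)&\ge c\int_{(0,1)^k}V_E(N_{R(t)})\,r_1\cdots r_k\,dt\\
&\ge c\int_{(0,1)^k}V_E(K_{X(t)})\prod_{i>k}\phi(s_i)
\prod_{i\le k}a_i\phi(s_i)\,dt\\
&=V(K)\int\phi(s_1)\cdots\phi(s_n)\,d\pi(s).\qedhere
\end{align*}
\end{proof}

\section{Dar's inequality and the parallel sum}

Theorem \ref{volumes} follows from Theorem \ref{main} and the next result.

\begin{theo}
If $K,L\in\cK^n_o$ and $(K,L)$ has a spectrum, then \eqref{dar} and
\eqref{harm} hold.
\end{theo}

\begin{proof}
Let $\pi$ be a spectrum. By \eqref{spec} and the Cauchy--Schwarz inequality,
\begin{align*}
V(K+L)V(K:L)&\ge V(K)^2\int\prod_i(1+s_i)\,d\pi\int\prod_i\frac{s_i}{1+s_i}\,d\pi\\
&\ge V(K)^2\Big(\int\sqrt{s_1\cdots s_n}\,d\pi\Big)^2=V(K)V(L).
\end{align*}
This is \eqref{harm}.

For \eqref{dar}, put
\[
\xi=\Big(\frac{V(K)V(L)}M\Big)^{1/n},\qquad \eta=M^{1/n},\qquad
\theta=\frac{\xi}{\xi+\eta},
\]
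and $\gamma=\theta^{-\theta}(1-\theta)^{\theta-1}$. Since
$M\le\min\{V(K),V(L)\}$, we have $\frac12\le\theta<1$. The weighted
arithmetic-geometric mean inequality gives, for $s>0$,
\[
1+s=\max\{1,s\}+\min\{1,s\}\ge\gamma\,s^\theta\min\{1,s\}^{1-2\theta}.
\]
Let $J(s)=\prod_i\min\{1,s_i\}$. Applying \eqref{spec} to $\min\{1,s\}$ gives
\[
\int J\,d\pi\le\frac{V(K\cap L)}{V(K)}\le\frac M{V(K)}.
\]
The function $x\mapsto x^{1-2\theta}$ is convex and nonincreasing. So
\eqref{spec} for $1+s$, followed by Jensen's inequality, gives
\begin{align*}
V(K+L)&\ge\gamma^nV(K)\Big(\frac{V(L)}{V(K)}\Big)^\theta\int J^{1-2\theta}\,d\pi\\
&\ge\gamma^n\big(V(K)V(L)\big)^\theta M^{1-2\theta}
=\big(\gamma\,\xi^\theta\eta^{1-\theta}\big)^n=(\xi+\eta)^n.\qedhere
\end{align*}
\end{proof}

To see that \eqref{harm} strengthens \eqref{logBM}, start from $(h_K,h_L)$
and repeatedly replace a pair of functions by their arithmetic and harmonic
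means. By \eqref{harm}, the product of the volumes of the two Wulff shapes
never decreases. Both functions converge uniformly to $\sqrt{h_Kh_L}$, and the
limit is \eqref{logBM} with $\lambda=\frac12$.

\section{Comparison of cone-volume measures}

\begin{lemma}\label{major}
Let $\pi$ be a spectrum of $(K,L)$, and let $\chi:(0,\infty)\to\R$ be concave
and nondecreasing. Then
\[
\int_{\sn}\chi\Big(\frac{h_L}{h_K}\Big)\,d\bV_K\ge
\frac1n\sum_{i=1}^n\int\chi(s_i)\,d\pi(s),
\]
where the integrals on the right exist in $[-\infty,\infty)$.
\end{lemma}

\begin{proof}
Suppose first that $\chi\ge0$. For $\varepsilon>0$, apply \eqref{spec} to the
mean function $1+\varepsilon\chi$ to get
\[
V\big([h_K(1+\varepsilon\chi(h_L/h_K))]\big)\ge
V(K)\Big(1+\varepsilon\sum_i\int\chi(s_i)\,d\pi\Big).
\]
The claim then follows from \eqref{alek}. Adding a constant covers all $\chi$
that are bounded below.

In general, choose $0<\delta<\min h_L/h_K$ and replace $\chi$ on $(0,\delta)$
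by a supporting line at $\delta$. The new function is concave, nondecreasing,
bounded below, and at least $\chi$. It agrees with $\chi$ on the range of
$h_L/h_K$, so the claim for it implies the claim for $\chi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comparison}]
Suppose $f$ is concave and $f(1/s)$ is convex. Then $f$ is nondecreasing.
Indeed, otherwise concavity would force $f(1/s)\to-\infty$ as $s\to0$, which
is impossible for a convex function.

Let $\pi$ be a spectrum of $(K,L)$. Apply Lemma \ref{major} to $(K,L)$ with
$\chi(s)=-f(1/s)$, and then to $(L,K)$ with $\chi=f$. This gives
\[
\int_{\sn}f\Big(\frac{h_K}{h_L}\Big)\,d\bV_K\le
\frac1n\sum_{i=1}^n\int f(1/s_i)\,d\pi\le
\int_{\sn}f\Big(\frac{h_K}{h_L}\Big)\,d\bV_L.
\]

Conversely, suppose \eqref{comp} holds for all unconditional pairs in $\rn$.
Taking products with $[-1,1]^{n-2}$ shows that it holds for all unconditional
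pairs in the plane. Fix $s,t>0$ and $0<\theta<1$. Let
$K=[-s,s]\times[-t,t]$ and, for small $\varepsilon>0$,
\[
L=\{x\in[-1,1]^2:\ \theta|x_1|+(1-\theta)|x_2|\le1-\varepsilon\}.
\]
The measure $\bV_K$ gives mass $\frac12$ to each of $\{\pm e_1\}$ and
$\{\pm e_2\}$. On these two sets, $h_K/h_L$ equals $s$ and $t$.

The edges of $L$ with these normals have lengths $2-2\varepsilon/(1-\theta)$
and $2-2\varepsilon/\theta$, and $V(L)=4+O(\varepsilon^2)$. Put
$\delta=\varepsilon/(2\theta(1-\theta))$. Up to $O(\varepsilon^2)$, the
measure $\bV_L$ gives mass $\frac12-\theta\delta$ to $\{\pm e_1\}$, mass
$\frac12-(1-\theta)\delta$ to $\{\pm e_2\}$, and total mass $\delta$ to the
four remaining normals. At those four normals,
$h_K/h_L=(\theta s+(1-\theta)t)/(1-\varepsilon)$. So \eqref{comp} reads
\[
\delta\big(f(\theta s+(1-\theta)t)-\theta f(s)-(1-\theta)f(t)\big)+o(\delta)\ge0,
\]
and $f$ is concave. Interchanging $K$ and $L$ shows that $-f(1/s)$ also
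satisfies \eqref{comp}, so it too is concave.
\end{proof}

Finally, we explain why the case $f(s)=s$ implies \eqref{logM}. Applied to
the pair $(K,L+tK)$, it says that
\[
\frac1n\log V(L+tK)-\int_{\sn}\log\Big(\frac{h_L}{h_K}+t\Big)\,d\bV_K
\]
has nonnegative derivative in $t\ge0$. This function tends to
$\frac1n\log V(K)$ as $t\to\infty$. Comparing with $t=0$ gives \eqref{logM}.

\section{Bodies without hyperplane symmetries}

By the preceding remark, the next theorem strengthens van Handel's
logarithmic Minkowski inequality for zonoids \cite{vH}. Its proof transports
one measure onto two bodies at once, as in Alesker, Dar and Milman \cite{ADM}.
We use the following consequence of the theorems of Brenier and Caffarelli
(see \cite{ADM}). If $\rho$ is a smooth positive probability density on $\rn$
and $K$ is a convex body, then there is a convex $\varphi_K\in C^2(\rn)$ with
\begin{equation}\label{brenier}
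\nabla\varphi_K(\rn)\subset K,\qquad \det D^2\varphi_K=V(K)\rho.
\end{equation}

\begin{theo}\label{zonoid}
If $K,L,Z\in\cK^n_e$ and $Z$ is a zonoid, then
\begin{equation}\label{three}
\frac1n\int_{\sn}\frac{h_Kh_L}{h_K+h_L}\,dS_Z\ge
V(Z)^{\frac{n-1}n}\Big(\frac{V(K)V(L)}{V(K+L)}\Big)^{1/n}.
\end{equation}
Consequently, \eqref{comp} holds with $f(s)=s$ whenever $K\in\cK^n_e$ is a
zonoid and $L\in\cK^n_e$.
\end{theo}

\begin{proof}
By continuity we may assume that $Z=\sum_j[-v_j,v_j]$ is a zonotope. Let $I$
run over the sets of $n-1$ indices for which the $v_j$, $j\in I$, are linearly
independent. Let $u_I$ be a unit vector orthogonal to them, and let $d_I$ be
the $(n-1)$-dimensional volume of the parallelotope they span. Then
\[
S_Z=\sum_I2^{n-1}d_I\,(\delta_{u_I}+\delta_{-u_I}).
\]

Put $p(t)=1/\cosh^2t$, so that $\int_\R p=2$, and define
\[
H(z)=\sum_jp(v_j\cdot z)\,v_j\otimes v_j,\qquad z\in\rn.
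\]
The Cauchy--Binet formula gives $\int_{\rn}\det H=V(Z)$. It also gives, for
the cofactor matrix,
\[
\cof H=\sum_I\eta_I\,u_I\otimes u_I,\qquad
\eta_I(z)=d_I^2\prod_{j\in I}p(v_j\cdot z).
\]
The function $\eta_I$ is constant on lines parallel to $u_I$, and its integral
over $u_I^\perp$ is $2^{n-1}d_I$.

Take $\rho=\det H/V(Z)$ in \eqref{brenier}, and set
\[
A=D^2\varphi_K,\qquad B=D^2\varphi_L,\qquad Q=(A^{-1}+B^{-1})^{-1}.
\]
Since $u\cdot Qu$ is the minimum of $x\cdot Ax+y\cdot By$ over $x+y=u$, we
have $Q\le t^2A+(1-t)^2B$ for every $t$. Along any line with unit direction
$u$, the integrals of $u\cdot Au$ and $u\cdot Bu$ are at most $2h_K(u)$ and
$2h_L(u)$. Choosing $t=h_L(u)/(h_K(u)+h_L(u))$ shows that the integral of
$u\cdot Qu$ along the line is at most $2h_K(u)h_L(u)/(h_K(u)+h_L(u))$. By
Fubini's theorem,
\[
\int_{\rn}\tr(Q\cof H)\,dz\le\int_{\sn}\frac{h_Kh_L}{h_K+h_L}\,dS_Z.
\]

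On the other hand, $\det Q=\det A\det B/\det(A+B)$. The arithmetic-geometric
mean inequality therefore gives
\[
\frac1n\tr(Q\cof H)\ge V(Z)^{\frac{n-1}n}\big(V(K)V(L)\big)^{1/n}
\Big(\frac{\det(A+B)}\rho\Big)^{-1/n}\rho.
\]
The map $\nabla\varphi_K+\nabla\varphi_L$ is injective with values in $K+L$,
so $\int\det(A+B)\le V(K+L)$. Jensen's inequality now yields \eqref{three}.

If $K$ is a zonoid, take $Z=K$ and replace $L$ by $L/\varepsilon$. Then
\eqref{three} becomes
\[
\int_{\sn}\frac{d\bV_K}{1+\varepsilon h_K/h_L}\ge
\Big(\frac{V(L)}{V(L+\varepsilon K)}\Big)^{1/n}.
\]
Both sides equal $1$ at $\varepsilon=0$. Comparing their derivatives there
gives \eqref{comp} for $f(s)=s$.
\end{proof}

Our last result uses \eqref{logM} for arbitrary origin-symmetric bodies
\cite{OAI}, \cite[Theorem 1.2]{LSX}.

\begin{theo}\label{general}
If $K,L\in\cK^n_e$ and $0<q<1$, then
\[
\int_{\sn}\Big(\frac{h_K}{h_L}\Big)^q\,d\bV_K\le
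\frac{\pi q}{\sin\pi q}\int_{\sn}\Big(\frac{h_K}{h_L}\Big)^q\,d\bV_L.
\]
\end{theo}

\begin{proof}
By symmetry and the Brunn--Minkowski inequality, $V(K\cap(x+L))$ is largest at
$x=0$. Integrating over $x\in K+L$ gives the inequality of Rogers and Shephard
\cite{RS},
\[
V(K)V(L)\le V(K+L)V(K\cap L).
\]
Write $\lambda=h_K/h_L$, and let $t>0$. We use \eqref{logM} for the pair
$(K,K\cap tL)$, then the last inequality for $(K,tL)$, and then \eqref{logM}
for $(tL,K+tL)$. This gives
\begin{align*}
\int_{\sn}\max\{0,\log(\lambda/t)\}\,d\bV_K
&\le\frac1n\log\frac{V(K)}{V(K\cap tL)}
\le\frac1n\log\frac{V(K+tL)}{V(tL)}\\
&\le\int_{\sn}\log(1+\lambda/t)\,d\bV_L.
\end{align*}
Multiply by $t^{q-1}$ and integrate over $t>0$, using
\[
\int_0^\lambda t^{q-1}\log\frac\lambda t\,dt=\frac{\lambda^q}{q^2},\qquad
\int_0^\infty t^{q-1}\log\Big(1+\frac\lambda t\Big)\,dt
=\frac{\pi\lambda^q}{q\sin\pi q}.\qedhere
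\]
\end{proof}

\end{document}
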